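\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tO}{\tilde{O}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\rd}{rd}
\DeclareMathOperator{\sign}{sign}

\title{Optimal Lipschitz Decomposition of $\ell_p^d$ in Near-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Krauthgamer, Petruschka and Sapir proved that $n$ points in $\ell_p^d$, $p\ge2$, admit a Lipschitz decomposition with parameter $O(p^4\sqrt k)$, where $k=\min\{d,\log n\}$. We determine the best possible parameter as a function of all three of $p$, $d$ and $n$. Up to absolute constants, it is $\sqrt{k\cdot\min\{p,k,\log(2d/k)\}}$. Moreover, we sample a partition of optimal quality in expected time $\tO(nd)$, for every $p\in[1,\infty]$. The construction asks a random data point noisy questions about its coordinates. Their number of adaptive rounds is small, and their total sensitivity is paid for by the entropy of the point.
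\end{abstract}

\section{Introduction}

Many geometric algorithms start by cutting their input at random into clusters of small diameter, in such a way that nearby points are rarely separated. Such a decomposition is judged by its separation probabilities and by the time needed to sample it. We show that in $\ell_p^d$ both can be optimized at once, the first up to an absolute constant and the second up to a polylogarithmic factor.

For $p>2$, the recent constructions \cite{KP25,KPS25,NR26} reduce the problem to $\ell_2$ through Mazur maps, and lose a power of $p$ on the way. Our method works with the coordinates directly. We ask a random data point a sequence of noisy queries, and cluster together the points that give the same answers. A query can always be chosen so that its squared sensitivity is $O(p)$ times the information it reveals, and there are only $\log n$ bits to reveal. The main difficulty is that the right query depends on the earlier answers, whereas our fast sampler needs few rounds of adaptivity. We show that $(p+\log\log n)^{O(1)}$ rounds suffice, at no loss in quality.

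\subsection{Lipschitz Decomposition}

\begin{definition}[\cite{Bar96}]
A \emph{$(\beta,\Delta)$-Lipschitz decomposition} of a finite metric space $(\mathcal M,d_{\mathcal M})$ is a distribution over partitions of $\mathcal M$ into clusters of diameter at most $\Delta$, under which every two points $x,y$ are separated with probability at most $\beta\, d_{\mathcal M}(x,y)/\Delta$.
\end{definition}

For $p\in[1,\infty]$, $d\ge1$ and $n\ge2$, put $k=\min\{d,\log n\}$ and
\[
\bar\beta(p,d,n)=
\begin{cases}
k^{1/p} & \text{if } 1\le p\le 2,\\[2pt]
\sqrt{k\cdot\min\{p,\;k,\;\log(2d/k)\}} & \text{if } 2<p\le\infty.
\end{cases}
\]
Throughout, $\log$ is to base $2$, all hidden constants are absolute, and $\tO(\cdot)$ hides a factor $\log^{O(1)}(2nd)$. In particular, nothing hidden depends on $p$. Our main result is proved in Sections~\ref{sec:sampling}--\ref{sec:dimension}.

\begin{theorem}\label{thm:main}
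There is an algorithm that, given $p\in[1,\infty]$, a set of $n$ points in $\ell_p^d$ and $\Delta>0$, samples a partition from an $(O(\bar\beta(p,d,n)),\Delta)$-Lipschitz decomposition in expected time $\tO(nd)$.
\end{theorem}

Let $\beta_n^*(\mathcal M)$ be the infimum of all $\beta\ge1$ such that every set of at most $n$ points of $\mathcal M$ has a $(\beta,\Delta)$-Lipschitz decomposition for every $\Delta>0$. Section~\ref{sec:lower} gives a matching lower bound, which holds regardless of running time.

\begin{theorem}\label{thm:tight}
For all $p\in[1,\infty]$, $d\ge1$ and $n\ge2$, we have $\beta_n^*(\ell_p^d)=\Theta(\bar\beta(p,d,n))$.
\end{theorem}

For example, whenever $\log n\le d\le n$,
\[
\beta_n^*(\ell_\infty^d)=\Theta\Big(\sqrt{\log n\cdot\log\tfrac{2d}{\log n}}\Big).
\]

Theorem~\ref{thm:main} strengthens the bound $O(p^4\sqrt k)$ of Krauthgamer, Petruschka and Sapir \cite{KPS25}, and the bound $O(p^2\sqrt{\log n})$ of Naor and Ren \cite{NR26}. When $n$ is unrestricted, the optimal parameter is known to be $\Theta(d^{\max\{1/2,1/p\}})$, by \cite{CCGGP98} for $p\le2$ and by Naor \cite{Nao21} for $p>2$. For fixed $p\in(1,2)$, a bound of order $\log^{1/p}n$ goes back to Lee and Naor, see \cite{LN05,Nao21}.

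The joint dependence on $d$ and $n$ is not the minimum of a bound in $d$ and a dimension-free bound, even an optimal one. For $p=\infty$ and $d=\log n\cdot\log\log n$, both the bound $\sqrt d$ and the passage to $\ell_{\log d}$ give $\sqrt{\log n\cdot\log\log n}$, while the truth is $\sqrt{\log n\cdot\log\log\log n}$.

\subsection{Fast Algorithms}

The closest algorithmic work is by Krauthgamer, Petruschka and Petruschka \cite{KPP26}, see Table~\ref{tab:known}. They also announce an algorithm for $\ell_2$ that runs in near-linear time and is optimal up to $(\log\log n)^{O(1)}$ factors, and they observe that algorithms for $\ell_2$ transfer to $p>2$ with the losses of \cite{KPS25,NR26}. For $\ell_\infty^d$ with $d=\log^{O(1)}n$, Theorem~\ref{thm:main} gives parameter $O(\sqrt{\log n\log\log n})$. For $d=n^{\Omega(1)}$, it gives $O(\log n)$ and is faster by a factor of about $d$. Their $\ell_\infty$ algorithm provides the stronger guarantee of padding, which we do not address.

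\begin{table}[ht]
\centering
\begin{tabular}{llll}
\toprule
Range & Parameter & Time & Reference\\
\midrule
$p\ge2$ & $O(p^4\sqrt{\min\{d,\log n\}})$ & & \cite{KPS25}\\
$p\ge2$ & $O(p^2\sqrt{\log n})$ & & \cite{NR26}\\
$p\ge2$ & $O(\sqrt d)$ & & \cite{Nao21}\\
$p=2$ & $O(\sqrt{\varepsilon^{-1}\log n\log\log n})$ & $\tO(n^{1+\varepsilon}+nd^2)$ & \cite{KPP26}\\
$p=\infty$ & $O(\log n\log\log d)$ & $\tO(nd^2)$ & \cite{KPP26}\\
$1\le p\le\infty$ & $O(\beta_n^*(\ell_p^d))$ & $\tO(nd)$ & Theorem~\ref{thm:main}\\
\bottomrule
\end{tabular}
\caption{Decompositions of $n$ points in $\ell_p^d$. The first three rows are existence results.}
\label{tab:known}
\end{table}

\begin{remark}
By a standard argument, a point set of aspect ratio $\phi\ge 2$ has a spanner with stretch $O(\bar\beta)$ and $O(n\log n\log\phi)$ edges that is computable, with high probability, in expected time $\tO(nd\log\phi)$. Indeed, for each of $O(\log\phi)$ dyadic values of $\Delta$, sample $O(\log n)$ partitions and connect every cluster by a star.
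\end{remark}

\subsection{Origins of the Techniques}

Reducing the radius one scale at a time is taken from \cite{KP25,KPS25,NR26}. Adding up squared Hellinger distances and then applying correlated sampling is the idea behind \cite{Raz08,KORW08}. Our sampler subsamples at every node of a tree, in the spirit of the recursive sketches of \cite{AKK20}. The map into a cube in Section~\ref{sec:cube} is a clipped max-stable sketch \cite{And17}. The choice of a query uses Herbst's argument \cite{Led01}, and can be viewed as a smooth form of Indyk's dichotomy for $\ell_\infty$ \cite{Ind01}. Charging noisy queries to an entropy is familiar from differential privacy \cite{HR10}. The lower bound uses the random matrices that show the tightness of Spencer's discrepancy bound \cite{Spe85}.

\section{Preliminaries}

We count time in the real RAM model, with unit cost for elementary functions, for the floor function and for drawing a uniform random real. We write $a_+=\max\{a,0\}$.

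Call a random partition of a subset of $\ell_p^d$ \emph{$\gamma$-separating} if it separates every $x,y$ with probability at most $\gamma\|x-y\|_p$. If each cluster of a $\gamma$-separating partition is refined by a $\gamma'$-separating one, the result is $(\gamma+\gamma')$-separating. If a procedure is restarted until an event of probability at least $1/2$ occurs, then its separation probabilities and its expected time at most double.

\begin{definition}
A \emph{halving step} for $\ell_p^d$ with parameter $\gamma\ge1$ receives a set $S$ of at most $n$ points in the unit ball. It returns a $\gamma$-separating partition of $S$ and, for each cluster, a ball of radius $1/2$ that contains it.
\end{definition}

\begin{lemma}\label{lem:scales}
A halving step with parameter $\gamma$ and expected time $t|S|$ yields an $(O(\gamma),\Delta)$-Lipschitz decomposition of every set $S$ of at most $n$ points, in expected time $\tO((t+d)|S|)$.
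\end{lemma}
\begin{proof}
A randomly shifted grid of side $d\Delta$ is $(1/\Delta)$-separating, and its cells have radius at most $d^2\Delta$. While the radius bound $r$ exceeds $\Delta/2$, apply the halving step to each cluster, after translating and rescaling. This refinement is $(\gamma/r)$-separating. There are $O(\log 2d)$ refinements, and their parameters sum to at most $4\gamma/\Delta$.
\end{proof}

\begin{lemma}[Correlated sampling, cf.\ \cite{KT02}]\label{lem:corr}
Given nonzero, nonnegative, finitely supported vectors $W(x)$, one can assign to each $x$ a label $a$, with probability proportional to $W_a(x)$, so that $x$ and $y$ get different labels with probability at most $\|W(x)-W(y)\|_1/\|W(x)\|_1$. The time is linear in the number of nonzero entries.
\end{lemma}
\begin{proof}
Draw independent standard exponentials $E_a$, and assign to $x$ the label that minimizes $E_a/W_a(x)$. Let $W^-$ and $W^+$ be the entrywise minimum and maximum of $W(x)$ and $W(y)$. Both points get $a$ if $E_a/W_a^-<E_b/W_b^+$ for all $b\ne a$, which has probability at least $W^-_a/\|W^+\|_1$. Now sum over $a$.
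\end{proof}

\begin{theorem}[Mazur map \cite{BL00}, as stated in \cite{KPS25}]\label{thm:mazur}
Let $1\le q<p<\infty$ and $g(x)_i=\frac qp\sign(x_i)|x_i|^{p/q}$. For $x,y$ in the unit ball of $\ell_p$,
\[
\tfrac qp\,2^{1-p/q}\|x-y\|_p^{p/q}\le\|g(x)-g(y)\|_q\le\|x-y\|_p .
\]
\end{theorem}

\section{Sampling the Answers to Noisy Queries}\label{sec:sampling}

A sequence of noisy queries gives each point a distribution over lists of answers. We want to apply Lemma~\ref{lem:corr} to these distributions, but their supports are exponentially large. This section shrinks the supports by importance sampling. The sampling rates must be the same for all points, so we insert auxiliary queries that reveal roughly how likely the preceding answers were.

A \emph{query} on a finite set $S$ assigns to each $x\in S$ a nonnegative unit vector $v(x)\in\ell_2(\Z)$ with at most two nonzero entries. The point $x$ answers $j$ with probability $v_j(x)^2$. For $z\in\R$, define such a vector $\xi(z)$ by
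\[
\xi_j(z)=\cos\big(\tfrac\pi2(z-j)\big)\ \text{ if }|z-j|<1,\qquad \xi_j(z)=0\ \text{ otherwise}.
\]
The curve $\xi$ is continuous and piecewise smooth, and has speed $\pi/2$.

A \emph{schedule} is an ordered full binary tree $T$, of height at most $H$, where $H\ge1$. Its nodes are visited in post-order, and one query is asked at each node. A \emph{history} is the list of answers given so far, and a complete history is a \emph{transcript}. A \emph{strategy} specifies a query $v^\alpha$ for every history $\alpha$ whose next node is a leaf. We use two more parameters.
\begin{itemize}
\item A node is \emph{idle} for $x$ if $x$ always answers $0$ at all leaves of its subtree, whatever the history. Let $M\ge1$ bound, for every $x$, the number of nodes that are not idle for $x$.
\item Some internal nodes are marked \emph{adaptive}. At every other internal node, the strategy's queries in the right subtree must not depend on the answers in the left subtree. Let $c$ bound the number of steps from an adaptive node to its right child along any root-to-leaf path.
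\end{itemize}

The auxiliary queries are asked at the internal nodes. Each such node has parameters $(L,N)=(\sqrt H,M)$, except that the root has $(L,N)=(1,1)$. An answer $j$ at this node has \emph{rate}
\[
\sigma_j=\min\{1,\,Ne^{2(j+1)L}\}.
\]
For a list of answers $a$, let $\rho_a$ be the product of the rates of its auxiliary answers. Suppose that the two subtrees of the node produced the lists $a$ and $b$. Let $w_{ab}(x)$ be the product of the entries $v_j(x)$ over the queries $v$ and answers $j$ in these subtrees. The query at the node is
\[
x\mapsto \xi\big(L^{-1}\ln(w_{ab}(x)/\sqrt{\rho_{ab}})\big),
\]
interpreted as $\xi(0)$ if $w_{ab}(x)=0$. We write $\mu_x(\alpha)$ for the probability that $x$ produces the history $\alpha$. The first lemma says that the auxiliary queries cost only a constant factor.

\begin{lemma}\label{lem:stable}
Let $x,y\in S$. Let $\mathcal G$ be a set of transcripts, along each of which the queries at the leaves satisfy $\sum_\alpha\|v^\alpha(x)-v^\alpha(y)\|_2^2\le\varepsilon^2$. Then $\sum_{\omega\in\mathcal G}|\mu_x(\omega)-\mu_y(\omega)|=O(\varepsilon)$.
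\end{lemma}
\begin{proof}
Replace $v^\alpha$ by the constant query $\xi(0)$ whenever $\alpha$ is not a prefix of a transcript in $\mathcal G$. This does not affect the probabilities of transcripts in $\mathcal G$, and now the hypothesis holds along every transcript.

If the subtree of a node $t$ is entered with history $\alpha$, let $u^{t,\alpha}(x)$ be the nonnegative unit vector whose squared entries are the probabilities of the answer lists of $x$ in this subtree. Put
\[
\mathcal D(t,\alpha)=\sqrt{\mu_x(\alpha)\mu_y(\alpha)}\;\|u^{t,\alpha}(x)-u^{t,\alpha}(y)\|_2^2 .
\]
Let $t$ have children $t',t''$, so that $w_{ab}=u^{t',\alpha}_a\,u_b^{t'',\alpha a}$. Expanding inner products of unit vectors gives
\[
\sqrt{\mu_x(\alpha)\mu_y(\alpha)}\;\|w(x)-w(y)\|_2^2=\mathcal D(t',\alpha)+\sum_a\mathcal D(t'',\alpha a).
\]
The vector $u^{t,\alpha}$ arises from $w$ by applying to each entry the map $z\mapsto z\,\xi(L^{-1}\ln(z/\sqrt{\rho_{ab}}))$. Its derivative is $\xi+\xi'/L$, of squared norm $1+\pi^2/(4L^2)$ because $\xi\perp\xi'$. Hence
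\[
\mathcal D(t,\alpha)\le\Big(1+\frac{\pi^2}{4L^2}\Big)\Big(\mathcal D(t',\alpha)+\sum_a\mathcal D(t'',\alpha a)\Big).
\]
Along a root-to-leaf path, these factors multiply to at most $(1+\pi^2/4)e^{\pi^2/4}<42$. Therefore
\[
\|\sqrt{\mu_x}-\sqrt{\mu_y}\|_2^2\le 42\sum_\alpha\frac{\mu_x(\alpha)+\mu_y(\alpha)}2\,\|v^\alpha(x)-v^\alpha(y)\|_2^2\le42\varepsilon^2,
\]
where the norm on the left is over transcripts and $\alpha$ ranges over the histories that enter a leaf. Finally, $\|\mu_x-\mu_y\|_1\le2\|\sqrt{\mu_x}-\sqrt{\mu_y}\|_2$ by Cauchy--Schwarz.
\end{proof}

The procedure $\textsc{Sample}(t,\alpha)$ runs on a set of points and returns a sparse vector $U(x)$ for each of them. At a leaf, it returns $v^\alpha(x)$. At a node with children $t',t''$, it does the following.
\begin{enumerate}
\item Compute $U'=\textsc{Sample}(t',\alpha)$.
\item If $t$ is adaptive, compute $U^a=\textsc{Sample}(t'',\alpha a)$ for each label $a$, on the points with $U'_a(x)\neq0$. Otherwise, one call to $t''$ serves for all $a$.
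\item For each triple $(a,b,j)$, toss a coin of bias $\sigma_j$, common to all points. Writing $z=U'_a(x)U^a_b(x)$, set $U_{abj}(x)=\sigma_j^{-1/2}z\,\xi_j(L^{-1}\ln z)$ if the coin shows heads and $z>0$, and $U_{abj}(x)=0$ otherwise.
\end{enumerate}
Different calls use independent coins. Coins are tossed only when needed, and labels are stored as pointers in a hash table.

By induction, $U_a(x)=u^{t,\alpha}_a(x)/\sqrt{\rho_a}$ if all the coins belonging to $a$ show heads, and $U_a(x)=0$ otherwise. This event has probability $\rho_a$ and does not involve $x$. The output at the root thus satisfies
\begin{equation}\label{eq:unbiased}
U_\omega(x)^2=Z_\omega\,\mu_x(\omega),\qquad\text{where $Z_\omega\ge0$ does not depend on $x$ and $\E Z_\omega=1$.}
\end{equation}

\begin{lemma}\label{lem:sample}
Let $s=2Me^{4\sqrt H}$ and $x\in S$. The output $U(x)$ at the root has $O(1)$ nonzero entries in expectation, and $\E\|U(x)\|_2^4\le4$. In expectation, $x$ takes part in at most $s^c$ calls to each node, and the time spent on it is $O(s^c(|T|+Ms^2))$, apart from evaluating the strategy.
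\end{lemma}
\begin{proof}
Consider a call to an internal node. Let $Y=\sum_aU'_a(x)^2\|U^a(x)\|_2^2$, so that $\E Y=1$, and condition on steps 1 and 2. An entry $z>0$ contributes to at most two values of $j$, and both satisfy $z^2\le e^{2(j+1)L}\le e^{4L}z^2$.

By the upper bound, $U(x)$ has at most $2Ne^{4L}Y$ nonzero entries in conditional expectation. Unconditionally, this is $O(1)$ at the root and at most $s$ elsewhere. So each step from an adaptive node to its right child multiplies the expected number of calls involving $x$ by at most $s$, and step 3 takes expected time $O(s^2)$ for $x$. At an idle node, $U(x)$ is a single entry equal to $1$, since $\sigma_0=1$, and step 3 takes constant time.

By the lower bound, $\sigma_j\ge Nz^2$ whenever $\sigma_j<1$. Hence $\|U(x)\|_2^2$ has conditional mean $Y$ and conditional variance at most $Y/N$. Using convexity and the independence of the calls,
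\[
\E\|U(x)\|_2^4\le\E Y^2+\tfrac1N\le\E\|U'(x)\|_2^4\cdot\sup_a\E\|U^a(x)\|_2^4+\tfrac1N .
\]
By induction, the fourth moment at a node other than the root is at most $(1+1/M)^m$, where $m$ counts the non-idle nodes in its subtree. At the root it is therefore at most $e+1<4$.
\end{proof}

The non-adaptive case already implements the noise-resistant rounding of \cite{KORW08}, which we need as a subroutine.

\begin{lemma}\label{lem:round}
Given finitely many vectors in $\R^d$, each with at most $k\ge1$ nonzero coordinates, one can sample $\rd(x)\in\Z^d$ for each of them so that $\|\rd(x)-x\|_\infty<1$ and $\Pr[\rd(x)\ne\rd(y)]=O(\|x-y\|_2)$. The expected time is $O(d)\cdot(k\log 2d)^{O(1)}$ per vector.
\end{lemma}
\begin{proof}
Use a balanced schedule with $d$ leaves and no adaptive nodes, and ask $\xi(x_i)$ at leaf $i$. We may take $H=\lceil\log 2d\rceil$, $M=k(H+1)$ and $c=0$, so $s^2=O(M^2d)$. Let $W_\omega(x)=U_\omega(x)^2$, and add a label $\bot$ with $W_\bot(x)=(\frac12-\|U(x)\|_2^2)_+$. Then $\|W(x)\|_1\ge\frac12$, and by \eqref{eq:unbiased} and Lemma~\ref{lem:stable},
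\[
\E\|W(x)-W(y)\|_1\le2\|\mu_x-\mu_y\|_1=O(\|x-y\|_2).
\]
Apply Lemma~\ref{lem:corr}. If $x$ gets a transcript, let $\rd(x)$ be its $d$ answers at the leaves. Repeat with fresh randomness on the points that get $\bot$. By the Paley--Zygmund inequality, $\|U(x)\|_2^2\ge\frac12$ with probability at least $\frac1{16}$. Each point thus takes part in at most $16$ trials in expectation, and a union bound over the trials completes the proof.
\end{proof}

\section{Lipschitz Decomposition of $\ell_p$ Metrics}\label{sec:halving}

This section constructs a halving step whose parameter does not depend on the dimension. Let $\gamma_p=\log^{1/p}n$ for $p\le2$, and $\gamma_p=\sqrt{\min\{p,\log n\}\log n}$ for $p>2$.

\begin{proposition}\label{prop:halving}
There is an absolute constant $A\ge1$ such that for all $1\le p<\infty$, the space $\ell_p^d$ has a halving step with parameter $O(\gamma_p)$ and expected time $\tO((d+e^{Ap})|S|)$.
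\end{proposition}

The proof has three parts. We first map $S$ into a cube, so that distant points take the opposite values $0$ and $1$ in many coordinates. We then give a strategy after which two points with the same transcript are rarely opposite. Both its success and its sensitivity are controlled only on average over a prior on $S$, and the last part makes these guarantees hold for every point.

\subsection{Mapping into a Cube}\label{sec:cube}

\begin{lemma}\label{lem:cube}
Let $S$ be a finite subset of the unit ball of $\ell_p^d$, and let $\eta=e^{-6p}$. There is a random function $f:S\to[0,1]$ such that for all $x,y\in S$,
\begin{enumerate}
\item[(a)] $\E|f(x)-f(y)|^p\le(32\|x-y\|_p)^p$;
\item[(b)] if $\|x-y\|_p>\frac14$, then $\Pr[\,|f(x)-f(y)|=1\,]\ge2\eta$.
\end{enumerate}
One can evaluate $D$ independent copies of $f$ in expected time $O((d+D)|S|)$.
\end{lemma}
\begin{proof}
Replace $x$ by $(x_+,(-x)_+)\in\R^{2d}$. This preserves norms, does not increase distances, and shrinks them by at most a factor of $2$. Draw independent $\theta_i>0$ with $\Pr[\theta_i\ge a]=e^{-a^p}$. Let $g_i(a)=\min\{1,32(1-\theta_i/a)\}$ for $a>\theta_i$ and $g_i(a)=0$ otherwise, and put $f(x)=\max_ig_i(x_i)$.

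For $a>b\ge0$ we have $0\le g_i(a)-g_i(b)\le32(a-b)/a$. The difference vanishes unless $\theta_i<a$, which has probability at most $a^p$. So $\E|g_i(a)-g_i(b)|^p\le32^p(a-b)^p$, and summing over $i$ gives (a).

In (b), the new vectors are at distance more than $\frac18$. By symmetry we may assume $\|(x-y)_+\|_p\ge\frac1{16}$, and then $\|(\frac{31}{32}x-y)_+\|_p\ge\frac1{32}$. We have $f(y)=0$ exactly when $\theta_i\ge y_i$ for all $i$, which has probability $e^{-\|y\|_p^p}\ge1/e$. Given this, $f(x)=1$ with probability
\[
1-\exp\Big(-\sum_i\big((\tfrac{31}{32}x_i)^p-y_i^p\big)_+\Big)\ge1-\exp(-32^{-p})\ge\tfrac12\,32^{-p}.
\]
Since $32^{-p}/(2e)\ge2\eta$, this proves (b).

For each $i$, generate the $D$ copies of $\theta_i$ lazily in increasing order, using the independent gaps between exponential order statistics and a lazily drawn permutation of the copies. A point $x$ only reads those below $x_i$, and one more. This is at most $2d+D\|x\|_p^p$ values in expectation.
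\end{proof}

For the rest of the section, set
\[
Q=\lceil40p\rceil,\qquad D=\lceil e^Q\ln n\rceil .
\]
Let $\hat x\in[0,1]^D$ list the values at $x$ of $D$ independent copies of $f$, and let $\delta(x,y)=D^{-1/p}\|\hat x-\hat y\|_p$. By (a),
\begin{equation}\label{eq:delta}
\E\,\delta(x,y)\le32\|x-y\|_p .
\end{equation}
Say that $x,y$ are \emph{opposite} at $i$ if $|\hat x_i-\hat y_i|=1$. Let $\mathcal E$ be the event that every pair with $\|x-y\|_p>\frac14$ is opposite at $\eta D$ or more coordinates. By (b) and a Chernoff bound, $\Pr[\mathcal E]\ge1-n^2e^{-\eta D/4}\ge\frac9{10}$.

\subsection{A Strategy with Few Rounds}

Assume now that $2\le p\le\ln n$, and fix the map $x\mapsto\hat x$. For a distribution $\nu$ and a positive function $\varphi$, write
\[
\Ent_\nu(\varphi)=\E_\nu[\varphi\ln\varphi]-\E_\nu\varphi\cdot\ln\E_\nu\varphi .
\]
This is nonnegative, homogeneous of degree one in $\varphi$, and concave in $\nu$. The following lemma finds a good query for a single coordinate.

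\begin{lemma}\label{lem:herbst}
Let $\zeta\in[0,1]$ be a random variable that takes each of the values $0$ and $1$ with probability at least $e^{-Q/4}$. Then some integer $\lambda$ with $1\le|\lambda|\le Q$ satisfies $\lambda^2\,\E e^{\lambda\zeta}\le32Q\Ent(e^{\lambda\zeta})$.
\end{lemma}
\begin{proof}
Let $K(\lambda)=\ln\E e^{\lambda\zeta}$ and $g(\lambda)=\lambda K'(\lambda)-K(\lambda)=\Ent(e^{\lambda\zeta})/\E e^{\lambda\zeta}$. Since $(K/\lambda)'=g/\lambda^2$,
\[
\int_{-Q}^Q\frac{g(\lambda)}{\lambda^2}\,d\lambda=\frac{K(Q)+K(-Q)}Q\ge\frac34-\frac14=\frac12 .
\]
We have $g'=\lambda K''$, and $0\le K''\le\frac14$ because $K''$ is the variance of a variable in $[0,1]$. So $g(\lambda)\le\lambda^2/8$, and the interval $[-1,1]$ contributes at most $\frac14$. Hence $g(\lambda)\ge\lambda^2/(8Q)$ for some real $\lambda$ with $1\le|\lambda|\le Q$. Rounding $\lambda$ away from zero does not decrease $g$, and at most doubles $|\lambda|$.
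\end{proof}

Let $\pi$ be a distribution with full support on $S$. We let a random point $X\sim\pi$ answer the queries, so each possible history defines a posterior distribution of $X$. (On impossible histories we ask $\xi(0)$.) For a distribution $\nu$ on $S$, put
\[
I_{i,\lambda}(\nu)=\Ent_\nu(e^{\lambda\hat x_i}),\qquad m_i(\nu)=\min\{\nu(\hat x_i=0),\,\nu(\hat x_i=1)\}.
\]
Both are concave in $\nu$. Let $R$ be the smallest perfect cube with $R\ge560Q^2\ln(7QD)$, and let $h=20\ln n/R$. As $Q\le\ln D$, we have $R=O(\log^3D)$.

The strategy has $R$ rounds of $D^2$ queries each. It maintains a set $G$ of \emph{open} coordinates, initially $[D]$. A round that starts with posterior $\nu$ goes as follows.
\begin{enumerate}
\item Remove from $G$ every $i$ with $m_i(\nu)<e^{-Q/4}$.
\item If now $|G|\le e^{-Q/4}D$, remove all the remaining coordinates.
\item For each $i\in G$, take $\lambda_i$ from Lemma~\ref{lem:herbst} applied to $\hat x_i$ under $\nu$, and define
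\[
\varphi_i(z)=\frac h{|G|}\cdot\frac{e^{\lambda_iz}}{I_{i,\lambda_i}(\nu)}\qquad(0\le z\le1).
\]
Ask $D$ times the query that $x$ answers by $1$ with probability $\varphi_i(\hat x_i)/D$, and by $0$ otherwise. For each $i\notin G$, ask $D$ times the constant query $\xi(0)$.
\end{enumerate}
We have $\Ent_\nu(\varphi_i(\hat x_i))=h/|G|$, and $\varphi_i$ varies by a factor of at most $e^Q$. Lemma~\ref{lem:herbst} and step 2 thus give
\begin{equation}\label{eq:cost}
\sum_{i\in G}\lambda_i^2\,\E_\nu\varphi_i(\hat x_i)\le32Qh,
\qquad
\lambda_i^2\varphi_i(z)\le\frac{32Qh\,e^{5Q/4}}D\quad\text{for all }z\in[0,1].
\end{equation}
In particular $\varphi_i\le640Qe^{Q/4}\le D/2$, so the answer $1$ has probability at most $\frac12$.

It remains to specify the schedule. A \emph{comb} is a full binary tree in which every right child is a leaf. Take a comb with $R^{1/3}$ leaves, replace each leaf by such a comb, and do this once more. This gives a tree with $R$ leaves, and we mark all its internal nodes adaptive. Then replace each leaf by a balanced tree with $D^2$ leaves and no adaptive nodes, which holds one round. For this schedule,
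\begin{equation}\label{eq:schedule}
c=3,\qquad H=O(R^{1/3}+\log D)=O(\log D),\qquad M=|T|=D^{O(1)}.
\end{equation}
Posteriors are always conditioned on the entire history, including the auxiliary answers.

All queries of a round are chosen before any of them is answered, so they may become uninformative during the round. The next lemma shows that this cannot happen often.

\begin{lemma}\label{lem:rounds}
With probability at least $\frac9{10}$, the set $G$ is empty in the last round.
\end{lemma}
\begin{proof}
Let $\nu_r$ be the posterior at the start of round $r$, and $G_r$ the set used in its step 3. Let $\nu_{R+1}$ be the final posterior and $G_{R+1}=G_R$. Posteriors form a martingale, so their concave functions do not increase in expectation. With $\mathcal H$ denoting Shannon entropy in nats, define
\[
\Psi_r=\sum_{i\in G_r}\ \sum_{1\le|\lambda|\le Q}I_{i,\lambda}(\nu_r)^{1/Q},
\qquad
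\Phi_r=\frac{\mathcal H(\nu_r)}h+28Q^2\ln(1+\Psi_r).
\]
Condition on the history before round $r$. If $G_r=\emptyset$, then $\E\Phi_{r+1}\le\Phi_r$. We claim that otherwise $\E\Phi_{r+1}\le\Phi_r-1$. For $i\in G_r$ let
\[
\kappa_i=\E I_{i,\lambda_i}(\nu_{r+1})\big/I_{i,\lambda_i}(\nu_r)\in[0,1],
\]
and let $\kappa$ be the average of these numbers.

First consider the entropy. Suppose that a query whose answer is $1$ with probability $q(x)=\varphi_i(\hat x_i)/D$ is asked when the posterior is $\nu'$. It lowers the expected entropy by the mutual information between $X$ and the answer, which is $\Ent_{\nu'}(q)+\Ent_{\nu'}(1-q)\ge\Ent_{\nu'}(q)$. By concavity,
\[
\E\Ent_{\nu'}(q)\ge\E\Ent_{\nu_{r+1}}(q)=\frac{\kappa_ih}{D|G_r|}.
\]
There are $D$ such queries for each $i\in G_r$, and the other queries do not raise the expected entropy. So the first term of $\Phi_r$ drops by at least $\kappa$ in expectation.

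Next consider $\Psi_r$. Each of its terms is concave in the posterior, and is at most $(Qe^Q)^{1/Q}\le3$, as $Q\ge80$. Hence $1+\Psi_r\le7Q|G_r|$. The term indexed by $(i,\lambda_i)$ is at least $(e^{-Q}/(32Q))^{1/Q}\ge\frac14$. By Jensen's inequality, in expectation it is multiplied by at most $\kappa_i^{1/Q}\le1-(1-\kappa_i)/Q$. Since $G_{r+1}\subseteq G_r$,
\[
\E\Psi_{r+1}\le\Psi_r-\frac{(1-\kappa)|G_r|}{4Q},
\qquad\text{so}\qquad
\E\ln(1+\Psi_{r+1})\le\ln(1+\Psi_r)-\frac{1-\kappa}{28Q^2}.
\]
Thus the second term of $\Phi_r$ drops by at least $1-\kappa$, and the claim follows. As $\Phi_{R+1}\ge0$ and the sets $G_r$ decrease,
\[
R\cdot\Pr[G_R\ne\emptyset]\le\Phi_1\le\frac R{20}+28Q^2\ln(7QD)\le\frac R{10}.\qedhere
\]
\end{proof}

For each possible transcript $\omega$, draw a \emph{center} $z_\omega\in S$ from the posterior given $\omega$, independently of everything else.

\begin{lemma}\label{lem:center}
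Suppose that $\mathcal E$ holds, and let $\omega$ be the transcript of $X$. Then $\Pr[\|X-z_\omega\|_p>\frac14]\le\frac15$.
\end{lemma}
\begin{proof}
Given that $i$ was removed in step 1 of some round, concavity gives $\E m_i(\nu_{R+1})\le e^{-Q/4}$. At most $e^{-Q/4}D$ coordinates are removed in step 2. Hence
\[
\E\Big[\mathbf 1_{G_R=\emptyset}\sum_im_i(\nu_{R+1})\Big]\le2e^{-Q/4}D .
\]
Given $\omega$, the points $X$ and $z_\omega$ are independent samples from $\nu_{R+1}$, so they are opposite at $i$ with probability at most $2m_i(\nu_{R+1})$. By $\mathcal E$ and Markov's inequality, the probability that $G_R=\emptyset$ and $\|X-z_\omega\|_p>\frac14$ is at most $4e^{-Q/4}/\eta\le4e^{-4p}\le\frac1{10}$. Now apply Lemma~\ref{lem:rounds}.
\end{proof}

\subsection{From the Strategy to a Partition}

\begin{lemma}\label{lem:weights}
Let $2\le p\le\ln n$, and let $\pi$ have full support on $S$. In expected time $O((d+D^{O(1)})|S|)$ one can sample nonnegative vectors $W(x)$, $x\in S$, and a center $z_\omega$ for each label $\omega$, such that
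\begin{enumerate}
\item[(a)] $W_\omega(x)>0$ implies $\|x-z_\omega\|_p\le\frac12$;
\item[(b)] $\E\,\pi\{x:\|W(x)\|_1\ge\frac14\}\ge\frac1{64}$;
\item[(c)] $\E\|W(x)-W(y)\|_1=O(\sqrt{p\log n})\,\|x-y\|_p$ for all $x,y\in S$.
\end{enumerate}
\end{lemma}
\begin{proof}
Draw the map $x\mapsto\hat x$ and run \textsc{Sample} on the strategy above. For a transcript $\omega$, let $J_i^\omega$ be the sum of the functions $\lambda_i^2\varphi_i$ over the rounds in which $i$ is queried. Put $\Lambda^\omega(\zeta)=\sum_iJ_i^\omega(\zeta_i)$ for $\zeta\in[0,1]^D$. With $B=320QhR=6400Q\ln n$ and $\psi(t)=\min\{1,(2-t)_+\}$, define
\[
\psi_\omega(x)=\psi\big(4\|x-z_\omega\|_p\big)\,\psi\big(\Lambda^\omega(\hat x)/B\big),
\qquad
W_\omega(x)=U_\omega(x)^2\,\psi_\omega(x).
\]
Part (a) is immediate.

\emph{Running time.} All proper ancestors of the root of a round are adaptive. A call to this root therefore knows the entire history $\alpha$, and runs exactly on the points with $\mu_x(\alpha)>0$. Up to a factor independent of $x$, the value $\mu_x(\alpha)$ is the product of the entries $U'_a(x)^2$ that led to the call. So the call can compute the posterior and its queries in time $D^{O(1)}$ per point; the set $G$ and the functions $\varphi_i$ are stored with the labels. By Lemma~\ref{lem:sample} and \eqref{eq:schedule}, \textsc{Sample} takes expected time $D^{O(1)}$ per point. Centers are needed only for labels in the output, where the posterior is proportional to $\pi(x)U_\omega(x)^2$. Each point has $O(1)$ such labels in expectation, so evaluating $\psi_\omega$ costs $O(d+RD)$ per point.

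\emph{Proof of (b).} By \eqref{eq:cost}, the transcript $\omega$ of $X$ satisfies $\E\Lambda^\omega(\hat X)\le32QhR=B/10$. By Markov's inequality and Lemma~\ref{lem:center}, $\psi_\omega(X)=1$ with probability at least $\frac7{10}\Pr[\mathcal E]\ge\frac12$. By \eqref{eq:unbiased} and Lemma~\ref{lem:sample}, the variable $Y=\|W(X)\|_1$ has $\E Y\ge\frac12$ and $\E Y^2\le4$. Hence $\frac14\le\E[Y\mathbf 1_{Y\ge1/4}]\le2\Pr[Y\ge\frac14]^{1/2}$.

\emph{Proof of (c).} Fix the map into the cube and the centers, and write $v=\hat x-\hat y$ and $\delta=\delta(x,y)$. By \eqref{eq:cost}, $J_i^\omega\le e^{2Q}B/D$ on $[0,1]$. So at every $\zeta$ with $\Lambda^\omega(\zeta)\le3B$, H\"older's inequality and $Q\le41p$ give, for $j\in\{1,2\}$,
\begin{equation}\label{eq:holder}
\sum_iJ_i^\omega(\zeta_i)|v_i|^j\le(3B)^{1-j/p}\big(e^{2Q}B\delta^p\big)^{j/p}\le C_0B\delta^j,
\end{equation}
where $C_0$ is absolute. Since $|(J^\omega_i)'|\le QJ_i^\omega$, the case $j=1$ shows that $\min\{\Lambda^\omega/B,3\}$ changes by at most $C_0Q\delta$ along the segment from $\hat x$ to $\hat y$. In particular,
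\[
|\psi_\omega(x)-\psi_\omega(y)|\le4\|x-y\|_p+C_0Q\delta .
\]

Suppose that $C_0Q\delta<1$, and let $\mathcal G=\{\omega:\Lambda^\omega(\hat x)\le2B\}$. Then $\Lambda^\omega(\hat y)\le3B$ for all $\omega\in\mathcal G$. For $q,q'\le\frac12$ we have $|\sqrt{1-q}-\sqrt{1-q'}|\le|\sqrt q-\sqrt{q'}|$. The $D$ queries about coordinate $i$ in one round therefore contribute at most
\[
2\Big(\sqrt{\varphi_i(\hat x_i)}-\sqrt{\varphi_i(\hat y_i)}\Big)^2\le\tfrac12\lambda_i^2\big(\varphi_i(\hat x_i)+\varphi_i(\hat y_i)\big)v_i^2
\]
to the sum in Lemma~\ref{lem:stable}. By \eqref{eq:holder} with $j=2$, that lemma applies to $\mathcal G$ with $\varepsilon^2=C_0B\delta^2$. As $\psi_\omega(x)=0$ outside $\mathcal G$, equation \eqref{eq:unbiased} yields
\begin{align*}
\E\|W(x)-W(y)\|_1&\le\sum_{\omega\in\mathcal G}|\mu_x(\omega)-\mu_y(\omega)|+\sum_\omega\mu_y(\omega)|\psi_\omega(x)-\psi_\omega(y)|\\
&=O\big((\sqrt B+Q)\delta+\|x-y\|_p\big).
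\end{align*}
The last bound also holds if $C_0Q\delta\ge1$, since the left side is at most $2$. Finally, $\sqrt B+Q=O(\sqrt{p\log n})$ because $p\le\ln n$, and we average over the map using \eqref{eq:delta}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:halving}]
Note that $D^{O(1)}=\tO(e^{O(p)})$. There are three cases.

\emph{The case $2<p\le\ln n$.} We use multiplicative weights. Apply Lemma~\ref{lem:weights} a total of $\tau=\lceil256\ln(2n)\rceil$ times. In each run, take $\pi(x)$ proportional to $2^{-\ell(x)}$, where $\ell(x)$ counts the earlier runs in which $\|W(x)\|_1\ge\frac14$. By (b), a run multiplies $\sum_x2^{-\ell(x)}$ by at most $1-\frac1{128}$ in expectation. The final sum thus has expectation at most $ne^{-\tau/128}\le\frac12e^{-\tau/256}$. So with probability at least $\frac12$, every $x$ ends with $\ell(x)\ge\tau/256$, and we restart if this fails.

Concatenate the $\tau$ vectors of each point. The resulting vectors have $\ell_1$ norm at least $\tau/1024$, and by (c) their expected $\ell_1$ distance is $O(\tau\sqrt{p\log n})\|x-y\|_p$. Lemma~\ref{lem:corr} gives the partition, and (a) gives the balls.

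\emph{The case $p\le2$.} Here $D=O(\log n)$. Cluster the points by $\rd(\hat x)$, using Lemma~\ref{lem:round}. Since $\|\hat x-\hat y\|_2\le D^{1/p}\delta(x,y)$, this is $O(\gamma_p)$-separating by \eqref{eq:delta}. Integers are rounded to themselves, so on $\mathcal E$ all clusters have diameter at most $\frac14$. Pick a member of each cluster as its center, and restart unless all points are within $\frac12$ of their centers.

\emph{The case $p>\max\{2,\ln n\}$.} Compute all distances $\delta(x,y)$, in time $O(|S|^2D)=O(e^pD|S|)$. Every pseudometric on $S$ has an $(O(\log n),e^{-7})$-Lipschitz decomposition that can be sampled in time $O(|S|^2)$ \cite{Bar96,CKR04}. Apply this to $\delta$. The result is $O(\log n)$-separating by \eqref{eq:delta}. On $\mathcal E$, pairs with $\|x-y\|_p>\frac14$ have $\delta(x,y)\ge\eta^{1/p}=e^{-6}$ and are separated. Verify and restart as in the previous case.
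\end{proof}

\section{Dependence on the Dimension}\label{sec:dimension}

Two tasks remain: removing $e^{Ap}$ from the running time, and replacing $p$ by $\log(2d/k)$ when the latter is smaller. For the first, one level of the recursion of \cite{KPS25} suffices.

\begin{lemma}\label{lem:fast}
If $1\le p\le2+\log d$, then an $(O(\gamma_p),\Delta)$-Lipschitz decomposition of $n$ points in $\ell_p^d$ can be sampled in expected time $\tO(nd)$.
\end{lemma}
\begin{proof}
For $p\le2$, combine Proposition~\ref{prop:halving} and Lemma~\ref{lem:scales}. For $p>2$, let $q=\max\{2,p/(2A)\}$. Then $e^{Aq}=O(d)$, so the same two results decompose subsets of $\ell_q^d$ with parameter $O(\gamma_q)\le O(\gamma_p)$, in expected time $\tO(d)$ per point.

Given a subset of the unit ball of $\ell_p^d$, map it into $\ell_q^d$ by Theorem~\ref{thm:mazur}, and decompose the image with diameter bound $\frac qp2^{1-2p/q}$. This bound is $\Omega(1)$ because $p/q\le2A$, and the preimages of the clusters have diameter at most $\frac12$. We obtain a halving step for $\ell_p^d$ with parameter $O(\gamma_p)$, and apply Lemma~\ref{lem:scales} again.
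\end{proof}

For the second task, we first make the points of each cluster nearly agree in all but $\log n$ coordinates, and then round the sparse vectors that remain.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\tau=\Delta/(4d^{1/p})$, so that $\ell_\infty$-diameter at most $4\tau$ implies $\ell_p$-diameter at most $\Delta$.

If $d\le\log n$, cluster the points by $\rd(x/\tau)$. By Lemma~\ref{lem:round}, this takes expected time $\tO(n)$, and $x,y$ are separated with probability $O(\|x-y\|_2/\tau)\le O(d^{\max\{1/2,1/p\}})\|x-y\|_p/\Delta$, as required.

Now let $d>\log n=k$ and $q=\max\{2,\log(d/k)\}$, so that $(d/k)^{1/q}\le2$. If $p\le q$, then $\gamma_p=\bar\beta(p,d,n)$ and Lemma~\ref{lem:fast} applies. Suppose that $p>q$, in which case $\sqrt k\le\gamma_q=O(\bar\beta(p,d,n))$.

View the points in $\ell_q^d$, and decompose them by Lemma~\ref{lem:fast} with diameter bound $\tau k^{1/q}$. Since $\|x-y\|_q\le d^{1/q-1/p}\|x-y\|_p$, a pair is separated with probability at most
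\[
O(\gamma_q)\,\frac{\|x-y\|_q}{\tau k^{1/q}}\le O(\gamma_q)\Big(\frac dk\Big)^{1/q}\frac{\|x-y\|_p}\Delta=O(\gamma_q)\,\frac{\|x-y\|_p}\Delta .
\]
In each cluster pick a member $z$, and map every point $x$ of the cluster to the vector $x'$ with
\[
x'_i=\sign(x_i-z_i)\,\big(|x_i-z_i|/\tau-1\big)_+ .
\]
As $\|x-z\|_q^q\le k\tau^q$, this vector has at most $k$ nonzero coordinates. Refine the cluster by $\rd(x')$, which takes expected time $\tO(d)$ per point. If $\rd(x')=\rd(y')$, then $\|x'-y'\|_\infty\le2$ and hence $\|x-y\|_\infty\le4\tau$. Finally, $x'-y'$ has at most $2k$ nonzero coordinates, so
\[
\|x'-y'\|_2\le(2k)^{1/2-1/p}\,\frac{\|x-y\|_p}\tau\le4\sqrt{2k}\Big(\frac dk\Big)^{1/p}\frac{\|x-y\|_p}\Delta\le8\sqrt{2k}\;\frac{\|x-y\|_p}\Delta .
\]
The refinement thus adds only $O(\sqrt k)$ to the parameter.
\end{proof}

\section{Lower Bound}\label{sec:lower}

The hard instances are linear images of a hypercube.

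\begin{proof}[Proof of Theorem~\ref{thm:tight}]
The upper bound is Theorem~\ref{thm:main}. For the lower bound we may assume $k\ge400$, since $\beta_n^*\ge1$ and $\bar\beta\le k$. Let $m=\lfloor k/40\rfloor$, and call $z\in\{0,\pm1\}^m$ \emph{dense} if it has more than $m/10$ nonzero entries. Suppose that $V$ is a $d\times m$ matrix whose columns have $\ell_p$ norm $1$, and that $\|Vz\|_p>\Delta$ for every dense $z$. We claim that $\beta_n^*(\ell_p^d)\ge\Delta/2$.

The set $V\{0,1\}^m$ has at most $n$ points. Take a $(\beta,\Delta)$-Lipschitz decomposition of it, and pull it back to $\{0,1\}^m$. Each cluster $C$ lies in a Hamming ball of radius $m/10$, so $|C|\le2^{m/2}$. By the edge-isoperimetric inequality \cite{Har64}, it spans at most $\frac12|C|\log|C|\le m|C|/4$ edges. Every partition thus cuts at least half of the $m2^{m-1}$ edges. Each edge is cut with probability at most $\beta/\Delta$, which proves the claim.

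For $p\le2$, let the columns of $V$ be distinct standard basis vectors, and take $\Delta=(m/10)^{1/p}$.

For $p>2$, let $t=\min\{p,k,\log(2d/k)\}$ and $u=\min\{t,m/10\}$, so that $u\ge1$ and $u=\Omega(t)$. We use the standard lower bound on binomial tails: for an absolute $c_0>0$ and all $1\le u\le\ell$, a sum of $\ell$ independent signs has absolute value at least $c_0\sqrt{u\ell}$ with probability at least $2^{-u-1}$.

Draw a $d\times m$ matrix $\Sigma$ of independent signs, and fix a dense $z$. The expected number of entries of $\Sigma z$ with absolute value at least $c_0\sqrt{um/10}$ is at least $2^{-t-1}d\ge k/4$. By a Chernoff bound, there are at least $2^{-t-2}d$ such entries, except with probability $e^{-k/32}<3^{-m}$. So some $\Sigma$ has this property for all dense $z$. For $V=d^{-1/p}\Sigma$, every dense $z$ then satisfies
\[
\|Vz\|_p\ge2^{-(t+2)/p}\,c_0\sqrt{um/10}\ge\tfrac14c_0\sqrt{um/10}=\Omega(\sqrt{tk}).
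\]
We may therefore take $\Delta=\Omega(\bar\beta(p,d,n))$.
\end{proof}

\section{Future Directions}

\subparagraph*{Other Norms.}
Our strategy relies on coordinates. What is the optimal parameter for $n$ matrices of a given size under a Schatten norm, and how fast can it be attained?

\subparagraph*{Padded Decompositions.}
Theorem~\ref{thm:main} protects pairs of points rather than whole balls. Can the padding parameter of \cite{KPP26} for $\ell_\infty^d$ be improved to $O(\log n)$, in time $\tO(nd)$?

\subparagraph*{Running Time.}
We made no attempt to optimize the constants or the exponent of the polylogarithmic factor, and both are large. It would be interesting to obtain optimal quality in time $O(nd\log(nd))$.

\end{document}
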